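# Perversely categorified Lagrangian correspondences at the chain level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the perverse sheaf of an oriented $(-1)$-shifted symplectic stack to a symmetric monoidal $\infty$-functor on Lagrangian correspondences. This is Joyce's conjecture together with all its higher coherences. We deduce that the oriented Lagrangians in any $0$-shifted symplectic stack form a category enriched in complexes, and that these categories form a symmetric monoidal $(\infty,2)$-category. This gives an unconditional chain-level version of the linearized symplectic $2$-category of Amorim and Ben-Bassat. No smoothness or properness is assumed.

## 1. Introduction

Weinstein [W] proposed to treat Lagrangian correspondences as the morphisms of a category, and Wehrheim and Woodward [WW] added Floer cohomology classes as $2$-morphisms. In the derived symplectic geometry of [PTVV], correspondences can always be composed, and they form higher categories [AB, Hau, CHS]. The intersection $X_{01}=X_0\times_SX_1$ of two oriented Lagrangians in a $0$-shifted symplectic stack $S$ is $(-1)$-shifted symplectic, so it carries the perverse sheaf $\mathcal P_{X_{01}}$ of [BBDJS, BBBJ]. Amorim and Ben-Bassat [AB] used its hypercohomology in place of Floer cohomology. Their $2$-category $\mathsf{LSymp}$ is conditional on a refinement [AB, Conjecture 5.22] of a conjecture of Joyce [JS, Conjecture 1.1].

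The case of attractor correspondences was settled in [KPS, De]. Khan, Kinjo, Park and Safronov have since announced a proof of Joyce's conjecture; see the introduction of [KKPS] and the statement in [DHKSV]. Two problems remain.

1. As stated there, the Lagrangian classes and their composition law live in triangulated categories. This leads to an analogue of the Donaldson–Fukaya category. An analogue of the Fukaya category requires all the higher homotopies. For smooth Lagrangians in complex symplectic manifolds, dg categories are available through deformation quantization and microsheaves [GS, CKNS].
2. For non-proper Lagrangians, ordinary hypercohomology cannot be the space of $2$-morphisms (Example 6.1).

We solve both. The coefficient ring $\mathbb F$ is $\mathbb Z$ or any field. Our orientations include an integer grading $k$ (Definition 3.1). Let $\mathcal B$ be the $\infty$-category of oriented $(-1)$-shifted symplectic stacks and oriented Lagrangian correspondences. Let $\mathcal E$ be the $\infty$-category of pairs $(X,\mathcal F)$ of a stack and a complex of sheaves, in which a morphism is a span $X_0\xleftarrow{h}M\xrightarrow{p}X_1$ with a map $h^*\mathcal F_0\to p^!\mathcal F_1$.

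**Theorem 1.1.** *The forgetful functor from $\mathcal B$ to spans of stacks lifts to a symmetric monoidal $\infty$-functor*
$$\mathcal B\longrightarrow\mathcal E,\qquad X\longmapsto (X,\mathcal P_X[-k_X]).$$
*The resulting maps $\mu_M:h^*\mathcal P_{X_0}[\operatorname{vdim}M]\to p^!\mathcal P_{X_1}$ are compatible with smooth covers of $M$ and change sign when the orientation is reversed. In Darboux charts they are obtained from the Thom class of a quadratic form by pullback and pushforward.*

On homotopy categories this gives the assertions of [AB, Conjecture 5.22], for graded orientations and with no properness hypothesis. The higher coherences give our main application.

**Theorem 1.2.** *There is a symmetric monoidal $(\infty,2)$-category $\mathsf{LSymp}$ whose categories of morphisms are enriched in complexes of $\mathbb F$-modules. Its objects are $0$-shifted symplectic stacks with a line bundle, and its $1$-morphisms are oriented Lagrangian correspondences. The complex of $2$-morphisms from $X_0$ to $X_1$ is*
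$$R\Gamma\big(X_1,\;p_{1!}\mathcal P_{X_{01}}\big)[k_0-k_1-\operatorname{vdim}X_0],\tag{1.1}$$
*where $p_1:X_{01}\to X_1$ is the projection.*

*There is a symmetric monoidal $2$-functor $\mathsf{Symp}^{or}_c\to\mathsf{LSymp}$ which is the identity on objects and $1$-morphisms. The $2$-morphisms of $\mathsf{Symp}^{or}_c$ are the oriented Lagrangians in $X_{01}$ which are proper over $X_1$.*

If $k_0=k_1=0$ and $X_0$ is proper over the ambient symplectic stack, the cohomology of (1.1) is the space $\mathbb H^\bullet(\mathcal P_{X_{01}}[-\operatorname{vdim}X_0])$ of [AB].

**Theorem 1.3.** *For a $1$-shifted symplectic stack $S$ there is an $(\infty,2)$-category $\mathsf{LLag}(S)$. Its objects are Lagrangians in $S$ with a line bundle, its $1$-morphisms are oriented relative correspondences, and its complexes of $2$-morphisms are given by (1.1). It receives a $2$-functor from the analogue $\mathsf{Lag}^{or}_c(S)$ of $\mathsf{Symp}^{or}_c$.*

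The proofs do not use Joyce's conjecture. We first construct the class of a Lagrangian in a global critical locus by specializing to the normal bundle. This step relies on Park's work [Pa], and the same specialization is used in K-theory in [CTZ, CO]. The use of real subspaces of an orthogonal bundle goes back to [BJ]; see also [OT]. A duality argument (Proposition 2.2) then turns these classes into a functor on all of $\mathcal B$, without any coherent choice of Darboux charts. We do not compare our classes with those of Khan, Kinjo, Park and Safronov.

Section 2 sets up sheaves on diagrams and proves the duality argument. Section 3 treats orientations. Section 4 constructs the classes on critical loci. Theorem 1.1 is proved in Section 5, and Theorems 1.2 and 1.3 in Section 6.

## 2. Sheaves on diagrams of correspondences

### 2.1. Review of the six operations

From now on, category means $\infty$-category and monoidal means symmetric monoidal. A *stack* is a derived Artin stack, possibly higher, locally of finite presentation over $\mathbb C$ and of constant virtual dimension. We bound the cardinality of atlases, so that stacks form a small category $\mathsf{St}$. A *classical equivalence* is a map which induces an equivalence of classical truncations. Proper maps are assumed representable. The degrees of a perfect complex refer to its cohomological Tor-amplitude.

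Let $D(X)$ be the derived category of all sheaves of $\mathbb F$-modules on the analytified classical truncation of $X$. The six operations [Sch, HM] give a lax monoidal functor $D:\mathsf{Span}(\mathsf{St})\to\mathsf{Pr}^L$, under which a span $M$ acts by $M_!=p_!h^*$. The associated cocartesian fibration is $\mathcal E$.

The categories $D(X)$ satisfy smooth descent. We have $p^!=p^*[2d]$ for $p$ smooth of dimension $d$, and $p_!=p_*$ for $p$ proper. For conic complexes on a vector bundle with projection $\pi$ we have $0^!=\pi_!$ [KS, Proposition 3.7.5].

**Definition 2.1.** A *diagram* on a monoidal category $\mathcal C$ is a lax monoidal functor $X:\mathcal C\to\mathsf{Span}(\mathsf{St})$. Thus each map $c_1\otimes\dots\otimes c_r\to c$ gives a span $\prod X_{c_i}\leftarrow X'\to X_c$. A *section* is a lift of the functor $X$ to $\mathcal E$. A *multiplicative section* is a lax monoidal lift.

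We use three ways of making multiplicative sections.

**(S1)** Suppose the spaces of maps $h^*(\boxtimes\mathcal F_{c_i})\to p^!\mathcal F_c$ are discrete. Then a multiplicative section with values $\mathcal F_c$ is just a choice of such maps compatible with identities and composition. For example, if the right legs are smooth of dimension $\sum m_{c_i}-m_c$, the trace maps make $\mathbb F[2m_c]$ a multiplicative section.

**(S2)** Call a map of diagrams $g:X\to Y$ *left cartesian* if its squares with the left legs are cartesian on classical truncations. Then $g_!$ is a monoidal transformation $D\circ X\to D\circ Y$. By [HA, §7.3.2], $g_!$ and $g^!$ act on multiplicative sections as an adjoint pair. The same holds for $g^*$ and $g_*$ when $g$ is *right cartesian*.

**(S3)** Suppose the $X_c$ carry functions $f$ which agree across the spans and add under products. Put
$$\phi(\mathcal F)=(R\Gamma_{\operatorname{Re}f\ge0}\mathcal F)_{\operatorname{Re}f=0}\;\simeq\;R\Gamma_{\operatorname{Re}f=0}(\mathcal F_{\operatorname{Re}f\le0}).\tag{2.1}$$
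Both sides are the restriction to $\{\operatorname{Re}f=0\}$ of the fibre of $\mathcal F\to j_*j^*\mathcal F$, where $j$ is the inclusion of $\{\operatorname{Re}f<0\}$.

The operation $\phi$ acts on multiplicative sections. Indeed, the sheaves supported on $\{\operatorname{Re}f\geq0\}$ are stable under the spans and under $\boxtimes$. The functor $R\Gamma_{\operatorname{Re}f\ge0}$ is right adjoint to their inclusion, and on these sheaves restriction to $\{\operatorname{Re}f=0\}$ is a monoidal localization.

Suppose $U$ is a smooth variety and $0$ is the only possible critical value of $f$. Then $\phi(\mathbb F_U)[\dim U]$ is the perverse sheaf of vanishing cycles. In this case the product map is the Thom–Sebastiani isomorphism [Ma].

### 2.2. Convolution

For a functor $X:\mathcal C\to\mathsf{Span}(\mathsf{St})$, let $\operatorname{Sect}(\mathcal C)$ be its category of sections. Write $\mathcal F\mapsto\langle c,\mathcal F\rangle$ for the left adjoint of evaluation at $c$. Thus
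$$\langle c,\mathcal F\rangle(c')=\operatorname*{colim}_{\gamma:c\to c'}\gamma_!\mathcal F.$$

Let $\mathcal C^\natural$ be the category of pairs $(c,\mathcal F)$, where a morphism $(c',\mathcal F')\to(c,\mathcal F)$ consists of $\gamma:c\to c'$ and a map $\mathcal F'\to\gamma_!\mathcal F$. A section $\Psi$ defines the presheaf $(c,\mathcal F)\mapsto\operatorname{Map}(\mathcal F,\Psi(c))$. This identifies $\operatorname{Sect}(\mathcal C)$ with the cocompletion of $\mathcal C^\natural$ which preserves the colimits in each $D(X_c)$. Such cocompletions are functorial and lax monoidal [HA, §4.8.1].

When $\mathcal C$ and $X$ are monoidal, we obtain a Day convolution with
$$\langle c,\mathcal F\rangle\circledast\langle c',\mathcal F'\rangle=\langle c\otimes c',\mathcal F\boxtimes\mathcal F'\rangle .$$
Its commutative algebras are the multiplicative sections [HA, §2.2.6]. Restriction along a monoidal functor $\pi$ has a monoidal left adjoint $\pi_\sharp$. If $\pi$ is a cocartesian fibration, $\pi_\sharp$ takes colimits along the fibres, so it commutes with base change.

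We also have
$$(\langle a,\mathcal F\rangle\circledast\Psi)(b)=\operatorname*{colim}_{(c,\ \gamma:a\otimes c\to b)}\gamma_!(\mathcal F\boxtimes\Psi(c)).\tag{2.2}$$
Both sides preserve colimits in $\Psi$, and they agree for $\Psi=\langle c',\mathcal F'\rangle$. The formula holds equally when $a$ and $b$ belong to a module category over $\mathcal C$.

### 2.3. Extending sections by duality

Let $F:\mathcal A\to\mathcal C$ be monoidal, and fix a monoidal diagram on $\mathcal C$. Suppose each $a\in\mathcal A$ comes with an object $a^-$ and a map $\varepsilon:a\otimes a^-\to1$ such that $F(\varepsilon)$ is the evaluation of a duality in $\mathcal C$. Its coevaluation $\eta$ need not come from $\mathcal A$.

Let $Q$ be a multiplicative section on $\mathcal C$, and put $Q_0=F^*Q$. Applying $Q(\eta)$ to the unit gives $\delta:\eta_!\mathbb F\to Q_0(a^-\otimes a)$. For a $Q_0$-module $\Psi$, define
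$$z_a:\Psi(a)\simeq(\varepsilon\otimes1)_!(\Psi(a)\boxtimes\eta_!\mathbb F)\xrightarrow{\ \cdot\,\delta\ }(\varepsilon\otimes1)_!\Psi(a\otimes a^-\otimes a)\longrightarrow\Psi(a).$$
This is natural in $\Psi$. By the triangle identity, it is the identity when $\Psi$ is restricted from a $Q$-module.

**Proposition 2.2.** *Let $\Phi$ be a commutative $Q_0$-algebra on which every $z_a$ is invertible. Then there is a commutative $Q$-algebra $P$ with $F^*P\simeq\Phi$ as $Q_0$-algebras.*

**Proof.** The functor $F^*:\operatorname{Mod}_Q\to\operatorname{Mod}_{Q_0}$ preserves colimits and has a monoidal left adjoint $\Lambda$. Put $T=F^*\Lambda$ and $P=\Lambda\Phi$. The unit $u:\Phi\to T\Phi$ is a map of algebras, and we show that it is an equivalence.

Consider a free module $\Psi=\langle a,\mathcal F\rangle\circledast Q_0$, so that $\Lambda\Psi=\langle Fa,\mathcal F\rangle\circledast Q$. In formula (2.2) for $\Lambda\Psi(Fb)$, the index category has a terminal object, namely the image of
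$$t=(a^-\otimes b,\ \varepsilon\otimes1).$$
So $T\Psi(b)$ is the term indexed by $t$ in the colimit for $\Psi(b)$. The map $\sigma:T\Psi(b)\to\Psi(b)$ from this term satisfies $u\sigma\simeq\mathrm{id}$.

By the Yoneda lemma, $z_a$ defines a module endomorphism $\zeta$ of $\Psi$. We have $u\zeta\simeq u$, because $z_a$ is the identity on $T\Psi$. On the colimit (2.2), $\zeta$ is induced by multiplication by $\delta$ together with the endofunctor
$$(c,\gamma)\longmapsto\big(a^-\otimes a\otimes c,\ \gamma\circ(\varepsilon\otimes1)\big)$$
of the index category. The maps $1\otimes\gamma$ form a natural transformation from this endofunctor to the constant functor at $t$. Hence $\zeta(b)\simeq\sigma w$ for some $w$, and
$$w\simeq u\sigma w\simeq u\zeta\simeq u.$$
So $\zeta(b)\simeq\sigma u$ for every $b$. It follows that $u$ identifies $T\Psi$ with the colimit of $\Psi\xrightarrow{\zeta}\Psi\xrightarrow{\zeta}\cdots$.

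Now let $\Psi'$ be any module on which all the $z_a$ are invertible. Then $\zeta$ acts invertibly on $\operatorname{Map}(\Psi,\Psi')$, so
$$u^*:\operatorname{Map}(T\Psi,\Psi')\to\operatorname{Map}(\Psi,\Psi')$$
is an equivalence. Free modules generate under colimits and $T$ preserves colimits, so this holds for every $\Psi$. Take $\Psi=\Phi$. Both $\Phi$ and $T\Phi$ are allowed as $\Psi'$, so $u:\Phi\to T\Phi$ is an equivalence. ∎

## 3. Orientations and critical loci

### 3.1. Orientations on Lagrangians

The Lagrangians in an $n$-shifted symplectic stack $S$ form a category $\mathsf{Lag}(S)$ [AB, CHS]. A morphism $M:X_0\to X_1$ is a Lagrangian in $X_{01}$. Its non-degeneracy is the condition
$$\mathbb T_{M/X_0}\simeq\mathbb L_{M/X_1}[n-2].\tag{3.1}$$

As $S$ varies, these categories form a monoidal cocartesian fibration over the category of $n$-shifted symplectic stacks and Lagrangian correspondences. We call its source the *total category*. A morphism in it from $X_0\to S_0$ to $X_1\to S_1$ consists of a correspondence $M:S_0\to S_1$ and a morphism $C:M\circ X_0\to X_1$. It is cocartesian when $C$ is the identity. Formally, the total category is a subcategory of the spans with local systems of [Hau], formed from arrows of stacks with a closed form on the target and a null-homotopy on the source.

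Lines will be $\mathbb Z/2$-graded, with the Koszul sign rule, and are restricted to reduced classical truncations. We write $K_{M/X}=\det\mathbb L_{M/X}$ and omit pullbacks. For $n=0$, (3.1) gives
$$\alpha_M:K_{X_1}\simeq K_{X_0}\otimes K_{M/X_0}^{2}.$$
By additivity of determinants, $\alpha$ is compatible with composition and products.

**Definition 3.1.** Let $S$ be $0$-shifted symplectic with a line $E$. An *orientation* of a Lagrangian $X\to S$ is an integer $k$, a line $R$ of parity $k$, and an isomorphism $R^2\simeq K_X\otimes E$.

An orientation of a morphism $M:X_0\to X_1$ with $k_1=k_0+\operatorname{vdim}(M/X_0)$ is an isomorphism $R_1\simeq R_0\otimes K_{M/X_0}$ with square $\alpha_M$.

A correspondence $X:S_0\to S_1$ is oriented by an integer and a line as above, with $R^2\simeq K_{X/S_0}\otimes E_0^{-1}\otimes E_1$. Under composition the lines are multiplied and the integers are added.

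These data lie in ordinary groupoids. They define a monoidal category $\mathsf{Symp}^{or}$ of pairs $(S,E)$, and an oriented total category over it with fibres $\mathsf{Lag}^{or}(S)$. The objects and $1$-morphisms of [AB] are obtained by taking $k=0$ and giving $E$ the parity of $\frac12\operatorname{vdim}S$. We put $\mathcal B=\mathsf{Lag}^{or}(\mathrm{pt})$. Every object of $\mathcal B$ or $\mathsf{Symp}^{or}$ has a dual, given by the opposite form, with the diagonal as coevaluation.

The category $\mathcal B$ acts on $\mathsf{Lag}^{or}(S)$ by products. A morphism $Z\otimes X_0\to X_1$ is the same as a morphism $Z\to X_{01}$, where $X_{01}$ is oriented by
$$R_{01}=R_1\otimes R_0^{-1}\otimes K_{X_0},\qquad k_{01}=k_1-k_0+\operatorname{vdim}X_0.\tag{3.2}$$

An *oriented Lagrangian* in $X\in\mathcal B$ is a Lagrangian $\ell:L\to X$ with an isomorphism $R_X\simeq K_L$ of square $\alpha_L$. The integer $n_L=\operatorname{vdim}L-k_X$ is then even. The morphisms $\mathrm{pt}\to X$ are those with $n_L=0$.

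**Definition 3.2** (after [Pa])**.** A *cover* is a morphism $L'\leftarrow C\to L$ in $\mathsf{Lag}(X)$ such that $C\to L$ is smooth and $C\to L'$ is a classical equivalence. We do not require surjectivity.

By (3.1), $\mathbb L_{C/L'}\simeq\mathbb T_{C/L}[3]$. This complex lies in degrees $\le-3$. Taking determinants gives, on $C$,
$$K_{L'}\simeq K_L.\tag{3.3}$$

### 3.2. Critical loci

An exact $(-1)$-shifted $2$-form is a function with a null-homotopy of its differential. Closed $(-1)$-shifted $2$-forms are naturally identified with the exact ones whose function vanishes on the reduced stack [KPS, §3], [Pa, Proposition 6.1.1]. We use this identification throughout.

A *potential* is a smooth variety $U$ with a function $f$ vanishing at its critical points. Consider the category of maps $T\to Y$ with a function $f$ on $Y$ and a null-homotopy of $df$ in $\mathbb L_Y|_T$. Each such object gives an exact form on $T$. The object $\operatorname{Crit}(f)\to U$ gives the symplectic form of the derived critical locus.

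Let $U_0\xleftarrow hV\xrightarrow pU_1$ be a span of potentials, with $h^*f_0\simeq p^*f_1$. There is a universal stack $\operatorname{Crit}_V\to V$ which completes it to a span in this category between the critical loci. It is the zero locus of $(df_0,df_1)$ in $h^*\mathbb L_{U_0}\times_{\mathbb L_V}p^*\mathbb L_{U_1}$, that is, the usual twisted conormal Lagrangian. Pushout squares of cotangent complexes are also pullback squares, so
$$\operatorname{Crit}_{V'}\circ\operatorname{Crit}_V\simeq\operatorname{Crit}_{V\times_{U_1}V'}.\tag{3.4}$$

If $p$ is smooth, $\operatorname{Crit}_V\to\operatorname{Crit}(f_0)\times_{U_0}V$ is the zero locus of a section of $\mathbb L_p[-1]$. It is therefore a classical equivalence with cotangent complex $\mathbb T_p[2]$. We obtain isomorphisms
$$K_{\operatorname{Crit}(f)}\simeq K_U^2,\qquad K_{U_1}\simeq K_{U_0}\otimes K_{\operatorname{Crit}_V/\operatorname{Crit}(f_0)}.\tag{3.5}$$

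**Definition 3.3.** The objects of $\mathcal A$ are triples $a=(U,f,m)$ of a potential and an integer. Its morphisms are the spans $(\operatorname{Crit}_V\to V)$ above with $p$ smooth of dimension $m_0-m_1$. We put $a^-=(U,-f,\dim U-m)$, and let $\varepsilon$ be given by $U\times U\leftarrow U\to\mathrm{pt}$.

Forgetting $U$ and $V$ is a monoidal functor to Lagrangian correspondences. It sends $\varepsilon$ to the evaluation.

An *orthogonal complex* is a perfect complex $N$ with a non-degenerate symmetric form. We also write $N$ for its total space and $q$ for the quadratic function on it. A *reduction by $A$* is a span $N_0\leftarrow N'\to N_1$, compatible with the forms, such that $A=\operatorname{fib}(N'\to N_1)$ lies in degrees $\leq0$ and the forms identify $\operatorname{cofib}(N'\to N_0)$ with $A^\vee$.

We need the following results of Hekking–Khan–Rydh [HKR] and Park [Pa].

**(P1)** A map $g:L\to U$ has a deformation space $\mathfrak D_{L/U}\to U\times\mathbb A^1$, which is a stack. A $T$-point of it is a function $t$ on $T$, a map $T\to U$, and a lift to $L$ over the derived zero locus of $t$. It is $U\times\mathbb G_m$ over $t\ne0$ and $N_L=\mathbb T_{L/U}[1]$ over $t=0$. The construction preserves fibre products, and sends a map of arrows with smooth components to a smooth map. We write $\iota:L\times\mathbb A^1=\mathfrak D_{L/L}\to\mathfrak D_{L/U}$.

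**(P2)** An isotropic lift $L\to\operatorname{Crit}(f)$ of $g$ is a null-homotopy of $(f,df)$ in $\mathcal O_L\times_{\mathbb L_L}g^*\mathbb L_U$, which Park calls an $f$-locked form. It determines, naturally and additively, an extension $\tilde f$ of $t^{-2}f$ to $\mathfrak D_{L/U}$. The restriction of $\tilde f$ to $N_L$ is quadratic, and it is non-degenerate exactly when $L$ is Lagrangian [Pa, §1 and Corollary 3.1.3].

**(P3)** For $p$ smooth, composition with $\operatorname{Crit}_V$ is base change along $h$ followed by symplectic pushforward along $p$. The latter is the zero locus of the moment map [Pa, Theorem A and the description following it]. It replaces $N_L$ by its reduction by $\mathbb T_p$.

**(P4)** The smooth local structure theorem of [Pa] gives two kinds of local models; see also [JS, BBBJ].

- Every Lagrangian in $\operatorname{Crit}(f)$ has jointly surjective covers of the form $\operatorname{Crit}_W\circ\,\mathrm{pt}$. Here $E\xleftarrow sW\to U$ is a span of potentials, $E$ is a vector space with a non-degenerate quadratic form, $\mathrm{pt}$ is its critical locus, and $W\to U$ is smooth.
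- Every $(-1)$-shifted symplectic stack $X$ has jointly surjective *charts*. These are Lagrangian correspondences $\operatorname{Crit}(f)\leftarrow V\to X$ whose left leg is a classical equivalence and whose right leg is smooth.

### 3.3. Vanishing cycles of orthogonal complexes

For an orthogonal complex $N$ on $L$, put $G(N)=0^!\phi(\mathbb F_N)$.

**Lemma 3.4.** *The complex $G(N)$ is a local system of rank one in degree $\operatorname{rk}N$, and it commutes with base change. The product maps for $G$ are isomorphisms. For a reduction by $A$, restriction and trace give an isomorphism $G(N_0)[2\operatorname{rk}A]\to G(N_1)$.*

**Proof.** Locally, a minimal model presents $N$ as a strictly self-dual complex of vector bundles. Put $E=N^0$ and $Z=\ker(E\to N^1)$. The map $Z\to N$ is smooth of dimension $e=(\operatorname{rk}E-\operatorname{rk}N)/2$. Write a superscript $-$ for the locus $\operatorname{Re}q\le0$. By (2.1),
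$$G(N)=\pi_!\mathbb F_{Z^-}[2e],$$
and this commutes with base change.

Work in one fibre. There $Z=B^\perp=B\oplus H$, where $B=\operatorname{im}(N^{-1}\to E)$ is isotropic and $H$ is non-degenerate. Choose real forms $E_-\subset E$ and $H_-\subset H$ on which $q$ is negative definite. The projection $E^-\to E_-$ along $iE_-$ is proper with convex fibres, and it restricts to a linear isomorphism on $B\oplus H_-$. Also $Z^-=B\times H^-$. Hence both $R\Gamma_c(E^-)$ and $R\Gamma_c(Z^-)$ restrict isomorphically to $R\Gamma_c(B\oplus H_-)$. So restriction from $E^-$ to $Z^-$ is an isomorphism, and
$$G(N)\simeq\operatorname{or}(E_-)[-\operatorname{rk}N].\tag{3.6}$$
In these terms the product maps multiply Thom classes, so they are isomorphisms.

For a reduction, the trace along the smooth map $N'\to N_1$ induces an isomorphism on $0^!$. Restriction from $N_0$ to $N'$ can be tested at a point. There $N'\to N_0$ is an isomorphism on negative cohomology and the inclusion of a coisotropic subspace on $H^0$. The preceding calculation applies. ∎

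The next lemma fixes all the signs.

**Lemma 3.5.** *Multiply the two isomorphisms (3.5) and the isomorphism (3.3) by $c_1^{\dim U}$, $c_2^{\dim p}$ and $c_3^{\dim(C/L)}$ respectively, for suitable universal constants $c_i\in\mathbb C^\times$. Then the following hold.*

*(a) With $R=K_U$ and $k=\dim U-2m$, critical loci define a monoidal functor $F:\mathcal A\to\mathcal B$. The isomorphism (3.3) carries orientations to orientations.*

*(b) An orientation of $L\to F(a)$ determines a generator of $G(N_L)$, which changes sign with the orientation. These generators are compatible with products, with composition with morphisms of $\mathcal A$, and with covers.*

**Proof.** It suffices to take $\mathbb F=\mathbb Z$. We first construct a multiplicative isomorphism of graded lines
$$\kappa:G(N)[\operatorname{rk}N]\otimes\mathcal O\simeq\det N.$$
In the presentation above, send an orientation of $E_-$ to the wedge product of an oriented orthonormal frame, and identify $\det E$ with $\det N$ by pairing $N^{<0}$ with $N^{>0}$.

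At a point, the presentation is an orthogonal sum of its cohomology, a hyperbolic complex on an acyclic complex in negative degrees, and copies of the acyclic complex $\mathbb C\to\mathbb C^2\to\mathbb C$. The second summand does not affect $\kappa$. Each copy of the third contributes a universal factor $\xi$. Fix a square root of $\xi$ and multiply by $\xi^{-\operatorname{rk}E/2}$. Then $\kappa$ is independent of the presentation, so it glues.

We now compare isomorphisms of lines which depend only on linear data and commute with sums and base change. The ratio of two of them is multiplicative and can be computed at points. It is constant in families over $\mathbb A^1$, because its square is an invertible regular function. In particular, a ratio which depends only on a complex $A$ has the form $c^{\operatorname{rk}A}$, since $\mathbb C[j]\oplus\mathbb C[j+1]$ deforms to an acyclic complex. The same holds for orthogonal complexes, which are sums of quadratic lines and hyperbolic complexes.

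An orientation of $L\to\operatorname{Crit}(f)$ is a trivialization of $\det N_L=K_L\otimes K_U^{-1}$ with a prescribed square. Compare this square with the square of $\kappa$ of a generator. The linear data at a point are $N_L$ and the map $\tau:\mathbb T_U\to N_L$. Indeed $\mathbb T_L=\operatorname{fib}\tau$, and the Hessian of $f$ is the pullback of the form along $\tau$. Scaling $\tau$ to zero shows that the ratio has the form $x^{\dim U}y^{\operatorname{rk}N_L}$. Choose $c_1$, and rescale $\kappa$ by a constant to the power $\operatorname{rk}N$, so that this ratio is $1$. Orientations now correspond to generators, multiplicatively.

A morphism of $\mathcal A$ gives a reduction by $A=\mathbb T_p$, by (P3). A cover gives a reduction by $A=\mathbb T_{C/L}[1]$, by (3.1). In each case there are two isomorphisms $\det N_0\simeq\det N_1$. One comes from Lemma 3.4 and $\kappa$, and the other from (3.5) or (3.3). Their ratio depends only on the isotropic map $A\to N_0$, and it is $1$ when $A=0$. Scaling this map to zero shows that the ratio is a constant to the power $\operatorname{rk}A$. We remove these two constants by choosing $c_2$ and $c_3$. This proves (b), and shows that both operations preserve orientations of Lagrangians in critical loci.

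Near any point of $\operatorname{Crit}(f_0)$ there is a Lagrangian through that point. To see this, write $f_0=\sum x_ig_i$ with $x_i$ and $g_i$ vanishing there, and use $s=(x,g)$ as in (P4). Testing on these Lagrangians shows that the second map in (3.5) is an orientation. Finally, the assertion about (3.3) for general $X$ reduces to critical loci by composing with the transpose of a chart. ∎

A chart of $X\in\mathcal B$ can be oriented étale locally, after adding a square to $f$ if the parity requires it.

## 4. Lagrangians in a critical locus

### 4.1. Two multiplicative sections

Let $\mathcal H$ be the category of oriented Lagrangians $\ell:L\to X$ with $X\in\mathcal B$. A morphism consists of $M:X_0\to X_1$ in $\mathcal B$ and an orientation-preserving cover $M\circ L_0\leftarrow C\to L_1$. Morphisms are composed in the total category of §3.1. The projection $\pi:\mathcal H\to\mathcal B$ is a monoidal cocartesian fibration. We write $\mathcal H(X)$ for its fibres.

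The spans $L_0\leftarrow C\to L_1$ form a diagram on $\mathcal H$. Their right legs are smooth of dimension $(n_{L_0}-n_{L_1})/2$, and $\ell$ is left cartesian. By (S1) and (S2), $\ell_!\mathbb F_L[n_L]$ is a multiplicative section. Hence so is
$$Q=\pi_\sharp\ell_!\mathbb F[n],\qquad Q(X)=\operatorname*{colim}_{L\in\mathcal H(X)}\ell_!\mathbb F_L[n_L].$$
Write $[L]:\ell_!\mathbb F_L[n_L]\to Q(X)$ for the canonical maps. When $n_L=0$, the map $[L]$ is the image of the unit under $Q(L)$.

On $\mathcal A$, the inclusion $i:\operatorname{Crit}(f)\to U$ is left cartesian. By (S1)–(S3) we obtain a multiplicative section
$$\Phi(U,f,m)=i^!\phi(\mathbb F_U[2m]).$$
This is the perverse sheaf of vanishing cycles shifted by $[-k]$.

### 4.2. Specialization

**Lemma 4.1.** *Let $g:L\to U$ be a map to a smooth variety, let $\rho:\mathfrak D_{L/U}\to U$ be the projection, and let $\mathcal F$ be a sheaf on $U$. Then $\iota^!(\rho^*\mathcal F\otimes\mathbb F_{t\in(0,\infty)})$ has zero stalks along $t=0$.*

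**Proof.** By the smoothness statement in (P1), we may replace $L$ by an affine smooth cover and $U$ by a variety smooth over it. So assume that $g$ is a closed immersion of affine schemes. Choose generators of $\pi_0\operatorname{fib}(\mathcal O_U\to\mathcal O_L)$, and let $s:U\to\mathbb A^r$ be the resulting functions. They embed the classical truncation of $\mathfrak D_{L/U}$ as a closed subscheme of $\{(u,y,t):s(u)=ty\}$. The embedding is an isomorphism over $t\neq0$, and $\iota$ is the inclusion of $\{y=0\}$.

Let $\mathcal F'$ be the pushforward of $\mathcal F$ along the graph of $s$. On $U\times\mathbb C^r\times[0,\infty)$, our sheaf is the pullback of $\mathcal F'$ along $(u,y,t)\mapsto(u,ty)$, tensored with $\mathbb F_{t>0}$. Its stalk at $(u,0,0)$ is zero. It remains to show that its cohomology on
$$O\times\{0<|y|<\epsilon\}\times[0,\epsilon)$$
vanishes in the colimit over $\epsilon>0$ and neighbourhoods $O$ of $u$.

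Put $\vartheta=y/|y|$ and $v=t|y|$. The map to $O\times S^{2r-1}\times[0,\epsilon^2)$ with coordinates $(u,\vartheta,v)$ is a topological submersion whose fibres are open intervals. Pullback along it therefore preserves cohomology. Our sheaf is pulled back from a sheaf which vanishes on $v=0$. Since the sphere is compact, the colimit is the cohomology of that sheaf on $\{u\}\times S^{2r-1}\times\{0\}$. This is zero. ∎

**Proposition 4.2.** *There is a map of multiplicative sections $\theta:F^*Q\to\Phi$. For the critical point of a non-degenerate quadratic form, $\theta[\mathrm{pt}]$ is the generator given by Lemma 3.5.*

**Proof.** We work on $\mathcal S=\mathcal A\times_{\mathcal B}\mathcal H$. A morphism gives a span of arrows
$$(L_0\to U_0)\longleftarrow(C\to V)\longrightarrow(L_1\to U_1),$$
over which the null-homotopies of (P2) are identified. By (P1) and (P2), the stacks $\mathfrak D_{L/U}$ and the spans $\mathfrak D_{C/V}$ form a diagram with compatible functions $\tilde f$. Its lax monoidal structure comes from fibre products over $\mathbb A^1$. Its right legs are smooth of dimension $m_0-m_1$.

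We check that $\iota$ is left cartesian. The relevant fibre product is $\mathfrak D_{C/Y}$, where $Y=L_0\times_{U_0}V$. The map $C\to Y$ is a classical equivalence with cotangent complex in degrees $\le-2$. If $T$ is classical, the derived zero locus of $t$ in $T$ is $1$-truncated. A lift of it to $C$ exists, because $T$ itself lifts. The space of lifts is contractible by the bound on the cotangent complex. Thus $C\times\mathbb A^1\to\mathfrak D_{C/Y}$ is a classical equivalence.

For a closed subset $I\subset[0,1]$, (S1) makes $\mathbb F_{t\in I}[2m]$ a multiplicative section of $\mathfrak D$. The projection $\mathrm{pr}:L\times\mathbb A^1\to L$ is right cartesian. So (S2) and (S3) give multiplicative sections
$$\Psi_I=\mathrm{pr}_*\,\iota^!\,\phi(\mathbb F_{t\in I}[2m])$$
of the diagram $L$, together with multiplicative restriction maps
$$G(N_L)[2m]=\Psi_{\{0\}}\longleftarrow\Psi_{[0,1]}\longrightarrow\Psi_{\{1\}}=\ell^!\Phi.\tag{4.1}$$

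For $t>0$, the functions $\operatorname{Re}\tilde f$ and $\operatorname{Re}f$ have the same sign. By (2.1), the fibre of the left arrow is therefore
$$\mathrm{pr}_*\,\iota^!\big(\rho^*\mathbb F_{\operatorname{Re}f\le0}\otimes\mathbb F_{t\in(0,1]}\big).$$
By Lemma 4.1 this equals $\mathrm{pr}_*(g^!\mathbb F_{\operatorname{Re}f\le0}\boxtimes\mathbb F_{(0,1]})$. It vanishes, because its support is proper over $L$ and $R\Gamma_c((0,1])=0$. So the left arrow of (4.1) is an equivalence.

We have $2m-\operatorname{rk}N_L=n_L$. Lemma 3.5(b) identifies $G(N_L)[2m]$ with $\mathbb F_L[n_L]$, compatibly with the structure maps. The mapping spaces involved are discrete, so this is an equivalence of multiplicative sections. Thus (4.1) gives $\mathbb F[n]\to\ell^!\Phi$. The adjunction for $\ell_!$, followed by the adjunction for the cocartesian fibration $\mathcal S\to\mathcal A$, turns it into $\theta$.

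For the origin of a quadratic space, the family $(\mathfrak D,\tilde f)$ is constant. This gives the last assertion. ∎

### 4.3. The diagonal

**Proposition 4.3.** *The maps $z_a$ are invertible on the $F^*Q$-algebra $\Phi$.*

**Proof.** Let $Y$ be a smooth subvariety of codimension $c$ in a potential $W$, and suppose the function vanishes on $Y$. Applying $\phi$ to its Thom class gives
$$\tau_Y:\mathbb F_Y\to\phi(\mathbb F_W)[2c].$$
The target is supported on the critical locus, so $\tau_Y$ factors uniquely through the restriction of $\mathbb F_Y$ to that locus.

Take for $Y$ the diagonal of $U\times U$, with function $f(y)-f(x)$. The associated Lagrangian is the diagonal $\Delta$ of $\operatorname{Crit}(f)$, and $\delta=[\Delta]$. We claim that locally $\theta[\Delta]=\pm\tau_Y$.

On a small open set $W\subset U\times U$, let $s_1:W\to\mathbb C^{u}$ cut out $Y$ transversally, where $u=\dim U$. Write $f(y)-f(x)=\langle s_1,s_2\rangle$. Then $s=(s_1,s_2)$ is a map of potentials to the hyperbolic space $E=\mathbb C^u\oplus\mathbb C^u$, and $Y\cap W$ is the transverse preimage of $J=0\oplus\mathbb C^u$.

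The Lagrangian of the span $\mathrm{pt}\leftarrow J\to E$ is the critical point of $E$. By (3.4), $\Delta|_W$ is the image of this point under the morphism $E\leftarrow W\to W$ of $\mathcal A$. Naturality of $\theta$ gives
$$\theta[\Delta]|_W=\pm s^*\theta[\mathrm{pt}].$$
Since $J$ is complementary to $E_-$, the class $\tau_J$ is an integral generator of (3.6). So $\theta[\mathrm{pt}]=\pm\tau_J$, and the claim follows from $s^*\tau_J=\tau_Y$.

The map $z_a$ depends locally on $\theta[\Delta]$. By multiplicativity of $\phi$, it is locally, up to sign, the image under $\phi$ of the following endomorphism of $\mathbb F_U[2m]$: multiply by the Thom class of the diagonal, and integrate over the first variable. That endomorphism is the identity. ∎

## 5. Joyce's conjecture

Propositions 2.2, 4.2 and 4.3 give a commutative $Q$-algebra $P$ on $\mathcal B$ with $F^*P\simeq\Phi$. In particular, $P$ is a lax monoidal functor $\mathcal B\to\mathcal E$. It remains to compute its values.

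For $L\in\mathcal H(X^\vee\otimes Y)$, multiply by $[L]$ and apply the evaluation of $X$. This gives
$$\mu_L:h^*P(X)[n_L]\to p^!P(Y).$$
These maps have three properties.

* If $n_L=0$, then $\mu_L=P(L)$, because $[L]$ is the image of the unit.
* They respect products and composition, because $[L'\circ L]$ is the contraction of the product $[L]\cdot[L']$.
* For a cover $L'$ of $L$, the map $\mu_{L'}$ is the pullback of $\mu_L$, because $Q$ is a colimit over covers.

**Lemma 5.1.** *Let $Z_i=F(U_i,f_i,m_i)$, and let $L\in\mathcal H(Z_0^\vee\otimes Z_1)$. Suppose that $H^1(\mathbb T_{L/Z_0}|_x)=0$ at every point $x$. Then $\mu_L$ is an isomorphism. Locally it is, up to sign, a composite of smooth pullback isomorphisms and Thom–Sebastiani isomorphisms for sums of squares.*

**Proof.** Fix $x\in L$. By the Morse lemma with parameters, étale locally
$$(U_i,f_i)=(U_i',f_i')\times\Big(\mathbb A^{r_i},\sum x_j^2\Big),$$
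where $f'_i$ has zero Hessian at the image of $x$. So $L$ is the product of a correspondence between the $\operatorname{Crit}(f_i')$ and the point correspondence between the quadratic factors. The latter is invertible and acts by an isomorphism of modules of rank one.

The hypothesis on $H^1$ is unchanged by covers. By (P4), we may assume that the first factor is defined by a span $E\xleftarrow sW\to U_0'\times U_1'$ with smooth right leg. At $x$ we then have
$$\mathbb T_{L/Z_0}=\big[T_{W/U_0'}\xrightarrow{ds}E\xrightarrow{ds^\vee}T^\vee_{W/U_1'}\big]$$
in degrees $0,1,2$. Put $I=ds(T_W)$ and $I_i=ds(T_{W/U_i'})$. The Hessians vanish, so $I$ is isotropic. The hypothesis says that $I_0=I_1^\perp$. Therefore
$$I_0\subset I\subset I^\perp\subset I_1^\perp=I_0,$$
and $I=I_0=I_1$ is a Lagrangian subspace of $E$.

Choose an isotropic complement $J$ of $I$. Near $x$, the variety $W'=s^{-1}(J)$ is smooth over both $U_i'$, and $f'_0=f'_1$ on it. By (3.4), our correspondence is $\operatorname{Crit}_{W'}$. Since $F^*P\simeq\Phi$, it acts by $\Phi(W')$, up to the sign comparing the orientations. Finally, $\Phi(W')$ is the composite of the smooth pullback isomorphisms for $U_0'\leftarrow W'\to U_1'$. ∎

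**Proposition 5.2.** *For an oriented chart $Z=\operatorname{Crit}(f)\leftarrow V\xrightarrow vX$, the map $\mu_V:P(Z)[n_V]\to v^!P(X)$ is an isomorphism.*

**Proof.** Let $d$ be the dimension of $v$, and let $V^t$ be the transposed correspondence. The span
$$V\circ V^t=V\times_ZV\longleftarrow V\longrightarrow X=\Delta_X$$
is a cover. Indeed, its non-degeneracy is the equivalence $\mathbb T_{V/Z}[-1]\simeq\mathbb L_{V/X}[-3]$ given by (3.1). Orient $V^t$ so that this cover preserves orientations.

Since $\mu_{\Delta_X}=\mathrm{id}$, the composite $\mu_V\circ\mu_{V^t}$ is the canonical isomorphism $v^*P(X)[2d]\simeq v^!P(X)$. So $\mu_V$ has a right inverse.

The other composite is $L=V\times_XV$. The complex $\mathbb T_{L/Z}$ is an extension of $\mathbb T_{V/Z}$, in degrees $\ge2$, by $\mathbb T_{L/V}$, in degrees $\le0$. By Lemma 5.1, $\mu_L$ is an isomorphism. By the composition rule, the pullback of $\mu_V$ to $L$ then has a left inverse, so it is invertible. As $L\to V$ is smooth and surjective, $\mu_V$ is invertible. ∎

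**Proof of Theorem 1.1.** Proposition 5.2 shows that $P(X)[k_X]$ is perverse and is given on charts by vanishing cycles. We have $P(\mathrm{pt})=\mathbb F$. On product charts, the map $P(X)\boxtimes P(Y)\to P(X\otimes Y)$ is the Thom–Sebastiani isomorphism. Hence $P$ is monoidal.

We now compare $P(X)[k_X]$ with $\mathcal P_X$. The latter is also identified with vanishing cycles on each oriented chart [AB, §5.3]. These identifications are compatible with smooth maps of critical charts and with adding squares; see [BBDJS, Theorems 5.4 and 6.9], [BBBJ, §4], and [KKPS] for higher stacks.

For two charts $V_0,V_1$, our transition map is $\mu_{V_1^t\circ V_0}$, and Lemma 5.1 applies to it. So it is given by the same local formula as the transition map of $\mathcal P_X$, up to sign. In the notation of that lemma, the orientations of the two charts give two isomorphisms
$$K_{W'}\simeq R_X\otimes K_{(\operatorname{Crit}_{W'})_{\rm cl}/X_{\rm cl}}.$$
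In both constructions the sign is their ratio, up to conventions for determinants. As in the proof of Lemma 3.5, the discrepancy between two such conventions depends only on ranks. Here these are $\dim U_i$, $\dim(V_i/X)$, $r_i$ and $\dim W'$. The last is irrelevant, since both transition maps commute with smooth pullback.

Suppose that the two charts have the same dimensions $\dim U$ and $\dim(V/X)$. Then $r_0=r_1$. The discrepancy is $+1$, as one sees by taking $V_0=V_1$ and a point of the diagonal.

Vanishing cycles have full support on the critical locus, so the discrepancies define a rank one local system on $X$. Every quasi-compact open substack can be covered by charts of the same dimensions, by multiplying with affine spaces and adding squares. The local system is thus trivial on every quasi-compact open substack, and hence trivial. This proves that $P(X)\simeq\mathcal P_X[-k_X]$.

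Compatibility with covers was noted above. Reversing an orientation is multiplication by the negatively oriented point, whose class is $-1$. Finally, for the local model (P4), naturality of $\theta$ gives
$$\theta[\operatorname{Crit}_W\circ\,\mathrm{pt}]=\Phi(W)\,\theta[\mathrm{pt}].$$
This is the Thom class of the quadratic form, pulled back along $s$ and pushed forward along $W\to U$. ∎

## 6. A linearization of $\mathsf{Symp}^0$ and $\mathsf{Lag}(S)$

### 6.1. Supports

**Example 6.1.** Regard $X=T^*[-1]\mathbb A^1$ as a Lagrangian in the point. Then $\mathcal P_{X^-\times X}=\mathbb F_{\mathbb A^2}[2]$, whose hypercohomology is $\mathbb F$ in degree $-2$. This admits no structure of unital graded algebra. So the formula for $2$-morphisms in [AB, Theorem 1.2] cannot hold for all Lagrangians.

The construction there uses properness of $X_{012}\to X_{02}$. That map is a base change of $X_1\to S$, and need not be proper. In the present example, formula (1.1) gives $\mathbb F$ in degree $0$.

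### 6.2. The linearized $2$-categories

**Proof of Theorem 1.2.** The oriented total category of §3.1 maps to $\mathsf{Span}(\mathsf{St})$ by $(X\to S)\mapsto X$. Form the cocartesian fibration over it with fibres $D(X)^{op}$, and project to $\mathsf{Symp}^{or}$. The composite is a monoidal cocartesian fibration with fibres $(\mathsf{Lag}^{or}(S)^\natural)^{op}$. Its transport functors and products preserve the colimits in the categories $D(X)$. By §2.2 we obtain a lax monoidal functor
$$\mathsf{Symp}^{or}\to\mathsf{Pr}^L,\qquad S\mapsto\operatorname{Sect}(\mathsf{Lag}^{or}(S)).$$

It lifts to modules over its value $\operatorname{Sect}(\mathcal B)$ at the unit. Since $P$ is a commutative algebra in $\operatorname{Sect}(\mathcal B)$, extension of scalars gives a lax monoidal functor
$$S\longmapsto\operatorname{Mod}_P\big(\operatorname{Sect}(\mathsf{Lag}^{or}(S))\big)$$
to presentable stable $\mathbb F$-linear categories.

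Let $\mathsf{Fuk}(S)$ be the opposite of the full subcategory on the modules $\widehat X=P\circledast\langle X,\mathbb F_X\rangle$, regarded as enriched in complexes [He]. A correspondence $M$ sends $\widehat X$ to $\widehat{M\circ X}$, and products send $(\widehat X,\widehat Y)$ to $\widehat{X\times Y}$. So $\mathsf{Fuk}$ is again a lax monoidal functor.

By adjunction, the complex of morphisms from $X_0$ to $X_1$ is $R\Gamma(X_1,\widehat X_0(X_1))$. By §3.1, the index category of (2.2) has the terminal object $X_{01}$. Its span is $X_{01}\times X_0\leftarrow X_{01}\to X_1$. Hence
$$\widehat X_0(X_1)=p_{1!}P(X_{01}).$$
Theorem 1.1 and (3.2) now give (1.1). Composition comes from the multiplication of $P$, so it is induced by $\mu$ of the triple intersection $X_{012}:X_{01}\otimes X_{12}\to X_{02}$.

All objects of $\mathsf{Symp}^{or}$ have duals, so it is a monoidal category enriched in itself. Transfer this enrichment along $\mathsf{Fuk}$, as is done for the $2$-category of kernels in [HM, §4.1 and Appendix C]. The result is a monoidal category $\mathsf{LSymp}$ with
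$$\mathsf{LSymp}(S_0,S_1)=\mathsf{Fuk}(S_0^\vee\otimes S_1).$$

Finally, consider the morphisms of the total category for which $p:C\to X_1$ is proper. They include the cocartesian morphisms and are closed under composition and products. The same transfer of enrichment, applied to this subcategory, defines $\mathsf{Symp}^{or}_c$.

For such morphisms, the units $\mathbb F_{X_1}\to p_*\mathbb F_C=p_!\mathbb F_C$ lie in discrete mapping spaces and respect composition and products. Thus $X\mapsto(X,\mathbb F_X)$ is a monoidal section of the fibration with fibres $D(X)^{op}$, and it preserves morphisms which are cocartesian over $\mathsf{Symp}^{or}$. Consequently $X\mapsto\widehat X$ is a monoidal transformation to $\mathsf{Fuk}$. Transfer of enrichment gives the required $2$-functor. ∎

**Proof of Theorem 1.3.** Consider the category of Lagrangians $Y\to S$ with a line $E$. Its morphisms are Lagrangians $X\to Y_{01}$, oriented as in Definition 3.1 by $R^2\simeq K_{X/Y_0}\otimes E_0^{-1}\otimes E_1$.

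The category $\mathsf{Symp}^{or}$ acts on it by products. A morphism $Z\otimes Y_0\to Y_1$ is the same as a morphism
$$Z\to\big(Y_{01},\ (K_{Y_0}\otimes E_0)^{-1}\otimes E_1\big)$$
in $\mathsf{Symp}^{or}$. So this category is enriched in $\mathsf{Symp}^{or}$ [He]. Transferring the enrichment along $\mathsf{Fuk}$ gives $\mathsf{LLag}(S)$. The monoidal transformation from the previous proof gives the $2$-functor. ∎
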